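# Lattice polymers are adsorbed by every attractive penetrable interface

Claude

*Autonomous unpublished manuscript*

**Abstract.** A self-avoiding walk on $\mathbb Z^d$ receives a reward $\beta$ for each of its sites in a hyperplane that it is free to cross. We prove that the walk is adsorbed for every $\beta>0$, in every dimension $d\ge2$. This settles a problem going back to Hammersley, Torrie and Whittington (1982). We prove the same for self-avoiding polygons, lattice trees, site animals and bond animals counted by bonds. For the three branched models we also show that a uniform polymer of size $n$ has diameter at most $n\exp(-c(\log\log n)^2)$ with high probability.

## 1. Introduction

### 1.1 The problem

Fix $d\ge2$. Write $x,y$ for the first two coordinates on $\mathbb Z^d$, and $\mathbf e_1,\mathbf e_2$ for the corresponding unit vectors. A *layer* is a set $\{y=h\}$. We consider five kinds of *polymer of size $n$*:

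- *walks*: self-avoiding nearest-neighbour sequences of $n$ sites;
- *polygons*: cycles with $n$ sites, where $n$ is always even;
- *lattice trees*: connected acyclic subgraphs with $n$ sites;
- *site animals*: connected sets of $n$ sites;
- *bond animals*: connected subgraphs with $n$ bonds.

We call the last three models *branched*. In each model, let $a_n$ count the polymers of size $n$ up to translation, and let $\mu=\lim a_n^{1/n}$. These limits are classical, and walks and polygons have the same $\mu$ [13, Section 3.2].

Let $H(P)$ be the number of sites of $P$ in $\{y=0\}$. Put

$$Z_n(\beta)=\sum_P e^{\beta H(P)},\qquad F(\beta)=\liminf_{n\to\infty}\frac1n\log Z_n(\beta)-\log\mu .$$

The sum is over polymers of size $n$ containing the origin, and walks must start there. Clearly $F(\beta)\le0$ for $\beta\le0$. The adsorption threshold is $\beta_c=\inf\{\beta:F(\beta)>0\}$. The problem is to show that $\beta_c=0$.

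### 1.2 Previous results

For walks, Hammersley, Torrie and Whittington [4] proved that the limit defining $F$ exists and that $0\le\beta_c\le\log(\mu_d/\mu_{d-1})$, where the subscript is the dimension. See [7] for trees.

Madras [12] records $\beta_c=0$ as a generally believed open problem. He proves it conditionally, assuming that a fraction at least $n^{-\delta}$ of the polymers of size $n$ have span at most $n/\log^2n$. For walks the assumption concerns bridges.

In high dimensions the lace expansion gives strong size estimates [5]. In low dimensions the known bounds for walks are far from Madras's assumption. Duminil-Copin and Hammond [3] proved that the displacement is $o(n)$. The best bound on $\mathbb Z^d$ for general $d$ is $n/\exp(c\log^*n)$, due to Arikök, Panagiotis, Pischke and Powell [1]. On the honeycomb lattice, Krachun and Panagiotis [9] obtained $O(n/\log n)$, and the preprint [14] announces $n^{3/4+o(1)}$. Those arguments use special properties of that lattice. I know of no earlier verification of Madras's assumption for branched polymers in low dimensions.

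### 1.3 New results

Constants $c,C>0$ depend only on $d$ and the model.

**Theorem 1.** *In each of the five models and for every $d\ge2$, we have $F(\beta)>0$ for all $\beta>0$. Thus $\beta_c=0$. In the branched models, for small $\beta>0$,*
$$F(\beta)\ge\exp\big(-\exp\big(C\sqrt{\log(1/\beta)}\big)\big).$$

Consequently a positive fraction of the polymer lies in the interface. Indeed, the Gibbs probability of $\{H\le nF(\beta)/(2\beta)\}$ is at most $(n+1)a_ne^{nF(\beta)/2}/Z_n(\beta)$, which decays exponentially.

Theorem 1 follows from a result on confinement. Let $a_n(T)$ count, up to translation, the polymers of size $n$ that meet at most $T$ layers. Define
$$\lambda_T=\log\mu-\liminf_{n\to\infty}\frac1n\log a_n(T)\ \ge 0 .$$

**Theorem 2.** *Let $d\ge2$.*

*(a) For walks and polygons, $\liminf_{T\to\infty}T\lambda_T=0$.*

*(b) For the branched models, $T\lambda_T\le\exp(-c(\log\log T)^2)$ for all large $T$.*

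**Theorem 3.** *In each branched model, for $d\ge2$ and large $n$, a uniform polymer of size $n$ has graph diameter at most $n\exp(-c(\log\log n)^2)$ with probability at least $1-\exp(-\frac12e^{\sqrt{\log n}})$.*

Theorem 3 verifies Madras's assumption for trees. For walks we bypass the assumption and do not prove it. We do not treat bond animals counted by sites, which is the convention for animals in [12].

### 1.4 The idea

Caravenna and Pétrélis [2] study a directed polymer attracted by an array of interfaces with spacing $T$. They identify its free energy as the exponential tilt that gives a renewal law total mass one. Using localization at a single interface, they then show that the array and the single interface have free energies differing by $o(1/T)$ (see the proof of their Lemma 7).

We run this comparison backwards. By averaging, an array gives any polymer a reward of order $\beta/T$ per site. A single interface therefore adsorbs if hopping between interfaces can be forbidden at a cost $o(1/T)$ per site. For walks we bound this cost through the total mass of a tilted renewal law, with Kesten's irreducible bridges in place of random walk excursions. For branched polymers we cut along long paths to obtain a substitute for the renewal structure.

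## 2. From many interfaces to one

**Proof of Theorem 1 from Theorem 2.** First consider any model other than walks. A polymer of size $n$ has at least $n/d$ sites. The $T$ arrays $\{y\in s+T\mathbb Z\}$, $0\le s<T$, partition the lattice, so one of them contains at least $n/(dT)$ of these sites.

If the polymer meets at most $T$ layers, it meets only one layer of that array. Translate one of its sites in this layer to the origin. This gives $Z_n(\beta)\ge a_n(T)e^{\beta n/(dT)}$, and hence
$$F(\beta)\ge\frac{\beta}{dT}-\lambda_T. \tag{1}$$
By Theorem 2, the right side is positive for some $T$. In the branched models, take $T=\lceil\exp\exp(C\sqrt{\log(1/\beta)})\rceil$ with $C$ large. Then $F(\beta)\ge\beta/(2dT)$, which gives the stated bound after increasing $C$.

Now consider walks. Opening a polygon at the origin is an injection into walks that preserves the set of sites. So $Z_n^{\rm walk}\ge Z_n^{\rm polygon}$ for even $n$. Deleting the last site gives $Z^{\rm walk}_{n}\le2de^\beta Z^{\rm walk}_{n-1}$, which handles odd sizes. Hence $F^{\rm walk}(\beta)\ge F^{\rm polygon}(\beta)>0$. ∎

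The same two maps show that $\lambda_T^{\rm walk}\le\lambda_T^{\rm polygon}$. It therefore suffices to prove Theorem 2(a) for polygons.

## 3. Walks and polygons

### 3.1 Bridges and cited results

In this section walks are taken up to translation. For a walk, let $N$ be its number of sites and let $W=\max y-\min y$. Note that $W\le N$.

A *bridge* is a walk whose first site minimizes $x$ and whose last site maximizes $x$. Bridges are concatenated by inserting one step $\mathbf e_1$ between them. A bridge is *irreducible* if no plane $\{x=h+\frac12\}$, $h\in\mathbb Z$, is crossed exactly once. Every bridge factors uniquely into irreducible ones. Prepending a step $\mathbf e_1$ identifies our $n$-site bridges with the usual $n$-step bridges.

For $0<z<1/\mu$, set
$$\chi(z)=\sum_{\text{walks}}z^N,\qquad U(z)=1+\sum_{\text{bridges}}z^N .$$
We use the following published results.

**(K)** (Kesten [8]; see [3, Lemma 2.2].) The weights $\mu^{-N}$ of the irreducible bridges sum to $1$. Write $\mathbb P,\mathbb E$ for this law. By unique factorization,
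$$U(e^{-t}/\mu)=1/\mathbb E[1-e^{-tN}]\qquad(t>0).$$

**(HW)** (Hammersley–Welsh; see [13, (3.1.13)].) We have $\chi(z)\le e^{2(U(z)-1)}$.

**(DH)** (Duminil-Copin–Hammond [3, Theorems 1.1 and 2.5].) For each $v>0$, the fraction of $n$-step walks that reach distance $vn$ from their starting point decays exponentially in $n$. Moreover, $\mathbb EN=\infty$.

A walk with $N\le LW$ reaches distance $N/(2L)$. Since $a_n=\mu^{n+o(n)}$, (DH) implies
$$\mathbb E[W;\,N\le LW]<\infty\qquad\text{for every }L>0. \tag{2}$$
An analogous consequence of (DH) is used in [10].

### 3.2 A tilted renewal criterion

**Lemma 4.** *Let $\lambda>0$ and $T\in\mathbb N$. If $\mathbb E[e^{\lambda N}(1-W/T)_+]>1$, then polygons satisfy $\lambda_{2T}\le\lambda$.*

*Proof.* Choose $n_0$ so that the expectation restricted to $\{N\le n_0\}$ still exceeds $1$. Put $z=e^\lambda/\mu$. For $1\le i,j\le T$, let $Q(i,j)$ be the sum of $z^N$ over irreducible bridges with $N\le n_0$ which, when started in layer $i$, stay in layers $1,\dots,T$ and end in layer $j$.

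Reversing a bridge and reflecting its $x$-coordinate shows that $Q$ is symmetric. Each bridge fits into $(T-W)_+$ vertical positions, so the entries of $Q$ sum to more than $T$. Testing on the constant vector shows that $Q$ has an eigenvalue $\rho>1$.

For large $k$ we have $\operatorname{tr}Q^{2k}\ge\rho^{2k}>2kn_0T$. Split this trace according to the starting layer and the total size. By unique factorization, we obtain a layer $i$, a size $s$, and a family $\mathcal G$ of more than $z^{-s}$ bridges of size $s$. All of them run from layer $i$ to layer $i$ within layers $1,\dots,T$.

Concatenating $r$ members of $\mathcal G$ gives $|\mathcal G|^r$ distinct bridges. At least $|\mathcal G|^r/(2rs)^d$ of these have the same end-to-end vector. Take an ordered pair of them. Place the first in layers $1,\dots,T$, running from $u$ to $v$. Place the second from $u+T\mathbf e_2$ to $v+T\mathbf e_2$. The two are disjoint.

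Join their initial sites by one step left, $T$ steps up and one step right. Join their final sites by $t$ steps right, $T$ steps up and $t$ steps left, where $1\le t\le s$. The result is a polygon of size $2rs+2T+2t$ that meets at most $2T$ layers and determines the pair. Every large even size has this form. Therefore
$$\liminf_n\frac1n\log a_n(2T)\ge\frac1s\log|\mathcal G|\ge\log\mu-\lambda .\qquad∎$$

### 3.3 Planes with few crossings

For a walk and an integer $k\ge1$, let $G_k$ be the number of planes $\{y=h+\frac12\}$, $h\in\mathbb Z$, that it crosses at least once and at most $k$ times. Such planes also play a central role in [3].

**Lemma 5.** *Let $0<z<1/\mu$, $U=U(z)$ and $D=8U^2/z$. Then*
$$\sum_{\text{walks}}z^N\Big(1+\frac1{2D^k}\Big)^{G_k}\le2e^{4U}.$$

*Proof.* Give each walk weight $z^N$. Call a walk *extremal* if each of its endpoints lies in its lowest or highest layer.

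By lattice symmetry, walks going from their lowest layer to their highest have total weight at most $U$. The same holds in the opposite direction. A walk with both endpoints in its lowest layer splits, at its first visit to its highest layer, into two such walks sharing one site. These walks therefore have weight at most $U^2/z$, as do their mirror images. Thus extremal walks have total weight at most $2U+2U^2/z\le D/2$.

Take a walk and mark $j\ge1$ of the planes counted by $G_k$. Delete all steps that cross marked planes. If there are $r$ such steps, then $1\le r\le jk$, and $r+1$ subwalks remain.

Every subwalk other than the first and last is extremal. Indeed, each of its endpoints is adjacent to a marked plane that the subwalk does not cross. The subwalks, together with the directions (up or down) of the deleted steps, determine both the walk and the marks. By (HW),
$$\sum_{\text{walks}}z^N\binom{G_k}{j}\le\chi(z)^2\sum_{r=1}^{jk}2^r(D/2)^{r-1}\le e^{4U}D^{jk}.$$
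The final bound also holds for $j=0$. Multiply by $(2D^k)^{-j}$ and sum over $j\ge0$. ∎

### 3.4 Proof of Theorem 2(a)

By Lemma 4, it suffices to prove the following.

**Proposition 6.** *For every $\theta>0$, there are infinitely many $T\in\mathbb N$ with*
$$\mathbb E[e^{\theta N/T}(1-W/T)_+]>1 .$$

*Proof.* Suppose that the expectation is at most $1$ for all large $T$. Put
$$p(T)=\mathbb P(W\ge T),\qquad q(T)=\mathbb E[\min(W/T,1)].$$
Then $p(T)\to0$. Also $p(T)>0$, because vertical segments are irreducible bridges.

Since $\mathbb E(1-W/T)_+=1-q(T)$, our supposition says that
$$\mathbb E[(e^{\theta N/T}-1)(1-W/T)_+]\le q(T).$$
Apply this with $4T$ in place of $T$, and use $q(4T)\le q(T)$. For large $T$ we get
$$\mathbb E\big[e^{\theta N/(4T)}-1;\ W<2T\big]\le2q(T). \tag{3}$$

*Step 1: the tail of $W$ varies slowly.* By (3),
$$\mathbb E[N;\,W<2T]\le\frac8\theta\,Tq(T).$$
As $\mathbb EN=\infty$, this forces $Tq(T)\to\infty$. For every $L>0$, it also gives
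$$\mathbb E[W;\,W<2T]\le\mathbb E[W;\,N\le LW]+\frac{8}{\theta L}\,Tq(T).$$
By (2), and since $L$ is arbitrary, $\mathbb E[W;W<2T]=o(Tq(T))$.

Both $q(T)-p(T)$ and $p(T)-p(2T)$ lie between $0$ and $\mathbb E[W;W<2T]/T$. Hence $q(T)/p(T)\to1$ and $p(2T)/p(T)\to1$. The nondecreasing sequence $u_i=-\log p(2^i)$ therefore satisfies
$$u_i\to\infty,\qquad u_{i+1}-u_i\to0,\qquad u_i=o(i). \tag{4}$$

*Step 2: tall irreducible bridges are long.* Let $i$ be large, and set
$$T=2^i,\qquad z=e^{-1/T}/\mu,\qquad k=\Big\lfloor\frac{i}{10u_i}\Big\rfloor .$$
By (4), $k\to\infty$. By (K) and $N\ge W$,
$$U=U(z)\le\frac{1}{(1-e^{-1})p(T)}\le2e^{u_i}=T^{o(1)}.$$
For large $i$ we thus have $D=8U^2/z\le e^{3u_i}$, and so $D^k\le e^{3i/10}\le\sqrt T$.

Consider a walk with $W\ge T$ and $N\le kT/2$. It crosses at least $T$ horizontal planes, and at most $T/2$ of them more than $k$ times. Hence $G_k\ge T/2$. Also $\mu^{-N}\le e^{k/2}z^N$. Lemma 5 now gives, for large $i$,
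$$\mathbb P(W\ge T,\ N\le kT/2)\le2e^{k/2+4U}\Big(1+\frac1{2\sqrt T}\Big)^{-T/2}\le e^{-\sqrt T/5}, \tag{5}$$
because $k+U=T^{o(1)}$.

*Step 3: the contradiction.* By (3) and Markov's inequality,
$$\mathbb P(W<2T,\ N>kT/2)\le\frac{2q(T)}{e^{\theta k/8}-1}.$$
Together with (5), this bounds $\mathbb P(T\le W<2T)$. Dividing by $p(T)$, we obtain
$$1-e^{-(u_{i+1}-u_i)}\le\frac{2q(T)/p(T)}{e^{\theta k/8}-1}+e^{u_i-\sqrt T/5}.$$
Both terms on the right are $o((u_i/i)^2)$. For the first, this is because $k\sim i/(10u_i)\to\infty$. For the second, it is because $1\le u_i\le i$ and $T=2^i$.

Hence $u_{i+1}-u_i\le(u_i/i)^2$ for all large $i$, and so
$$\frac1{u_i}-\frac1{u_{i+1}}\le\frac1{i^2}.$$
Sum this from $i$ to infinity. Since $u_j\to\infty$, we get $1/u_i\le1/(i-1)$. This contradicts $u_i=o(i)$. ∎

This proves Theorem 2(a), and with it Theorem 1 for walks and polygons.

## 4. Branched polymers

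### 4.1 Skeletons and counting bounds

Let $\Gamma$ be the lattice $\mathbb Z^d$ for trees and site animals, and its line graph for bond animals. Its degrees are at most $\Delta=4d$. An animal of size $n$, of either kind, is a connected set of $n$ vertices of $\Gamma$.

Fix a translation-invariant total order on the edges of $\Gamma$: order first by translation class, then lexicographically. The *skeleton* of an animal is the minimal spanning tree of the subgraph of $\Gamma$ that it induces. This is the unique spanning tree such that every other edge is larger than all edges of the tree path between its endpoints. That property passes to subtrees. The skeleton of a lattice tree is the tree itself.

We consider skeletons up to translation. In all three models:

- there are exactly $a_n$ skeletons with $n$ vertices;
- every subtree of a skeleton is a skeleton;
- two skeletons, each with a marked vertex, can be joined by an edge between the marks in at most $\Delta$ ways;
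- the diameter of a polymer exceeds that of its skeleton by at most $1$.

Give a skeleton with $n$ vertices the *weight* $\mu^{-n}$. Put $w_n=a_n\mu^{-n}$ and $w_0=1$. The standard concatenation at lexicographically extreme sites gives $a_ma_n\le a_{m+n}$. Hence $w_mw_n\le w_{m+n}\le1$.

The next lemma adapts known bounds of Madras [11] (upper) and Janse van Rensburg [6] (lower). We include a proof that covers all three models.

**Lemma 7.** *For $n\ge2$, we have $e^{-C(\log n)^2}\le w_n\le Cn^{-1/4}$.*

*Proof. Upper bound.* Take polymers $P,P'$ of size $n$. A site is determined by the two lines through it parallel to $\mathbf e_1$ and $\mathbf e_2$. So, in one of these two directions, at least $\sqrt{n/d}$ lattice lines contain a site of $P$.

For each such line, slide $P'$ in from infinity with its lexicographically first site on the line. Stop when the $\ell^1$ distance between the two site sets first equals $1$, and join them by a bond. For site animals, stop at distance $2$ and join them by a site.

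The result has size $2n$ or $2n+1$. The added bond or site is the only one whose removal leaves two components of size $n$. Each result therefore arises at most twice, so $\sqrt{n/d}\,a_n^2\le2\mu^{2n+1}$.

*Lower bound.* A skeleton with $n\ge2$ vertices has an edge splitting it into two parts of size at least $n/(2\Delta)$: take the edge from a centroid to its largest branch. Thus
$$w_n\le\Delta n^3\max w_mw_{n-m},$$
where the maximum is over $m$ with $\min(m,n-m)\ge n/(2\Delta)$. With $\tilde w_n=\Delta(2\Delta)^6n^3w_n$, this gives $\tilde w_n\le\max\tilde w_m\tilde w_{n-m}$.

Suppose that $\tilde w_n<1$ throughout an interval $[s,2\Delta s]$, where $s\in\mathbb N$. Then $\tilde w_n\le e^{-\varepsilon n}$ on that interval for some $\varepsilon>0$. By induction this holds for all $n\ge s$, contradicting $w_n^{1/n}\to1$.

Taking $s=\lfloor n/(2\Delta)\rfloor$, we see that every $n\ge2\Delta$ admits an $m\in[n/(4\Delta),n]$ with $w_m\ge cn^{-3}$. Now iterate $w_n\ge w_mw_{n-m}$. After $O(\log n)$ steps the remaining size is bounded. ∎

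### 4.2 Thin paths are rare

For a tree $\tau$, let $K_m(\tau)$ be the set of edges whose removal leaves two components with at least $m$ vertices each.

Let $\ell=m^{100}$, and let $v_0,\dots,v_\ell$ be a path in $\tau$. For $0<j<\ell$, the $j$th *bush* is the component of $v_j$ after the edges of the path are deleted. Let $b_j$ be its number of vertices, and let $g_j$ be its number of edges in $K_m(\tau)$. For all other integers $j$, set $b_j=g_j=0$. Call the path *$m$-thin* if
$$\sum_jb_j\le m\ell\qquad\text{and}\qquad\sum_jg_j\le\frac{\ell\log m}{100}.$$

**Lemma 8.** *For all sufficiently large $m$ and all $n$, the $n$-vertex skeletons containing an $m$-thin path have total weight at most $n^4e^{-m}$.*

A thin path can be cut in many ways. We show that each resulting piece has few candidates for its two attachment points, by guessing those points with a random procedure that sees only the piece.

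*Proof. Step 1: the guessing procedure.* In a rooted tree of degree at most $\Delta$, let $s(v)$ be the size of the subtree rooted at $v$. Let $f(v)$ be the number of vertices $u$ of that subtree with $s(u)\ge m$.

The *descent* starts at the root. While the current vertex has $s>m^3$, it moves to a child $u$ chosen with probability proportional to $f(u)^2$. This is well defined, since some child has $s\ge m^3/\Delta\ge m$. Once $s\le m^3$, the descent outputs a uniform vertex of the current subtree.

Given an unrooted skeleton $\sigma$ with at least one edge, delete a uniformly chosen oriented edge. Root the two components at its tail and head, and run independent descents in them. This outputs a random ordered pair of vertices.

Call $(\sigma,u,v)$ a *link* if $\sigma$ has at most $m^{101}$ vertices and $(u,v)$ is output with probability at least $1/(2m^{11})$. Each $\sigma$ occurs in at most $2m^{11}$ links. By Lemma 7, the total weight of all links is at most
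$$2m^{11}\sum_{s=1}^{m^{101}}w_s\le Cm^{87}. \tag{6}$$

*Step 2: good edges.* Fix an $m$-thin path in a skeleton $\tau$. For $0\le i<\ell$, "edge $i$" means $\{v_i,v_{i+1}\}$. Put
$$h_i=\sum_{r\ge1}\Big[\log\Big(1+\frac{g_{i+m+r}^2}{r^2}\Big)+\log\Big(1+\frac{g_{i+1-m-r}^2}{r^2}\Big)\Big],\qquad B_i=\sum_{j=i+1-m}^{i+m}b_j .$$
Call edge $i$ *good* if $h_i\le\log m$ and $B_i\le m^3$.

For $g\ge0$,
$$\sum_{r\ge1}\log(1+g^2/r^2)\le\int_0^\infty\log(1+g^2/r^2)\,dr=\pi g .$$
Thinness therefore gives $\sum_ih_i\le\frac{2\pi}{100}\ell\log m$ and $\sum_iB_i\le2m^2\ell$. So at most $(2\pi/100+2/m)\ell$ edges are not good, and at least $\ell/2$ are good.

*Step 3: good edges produce links.* Let edge $i$ be good, and let $i<t<\ell$. Consider the part of $\tau$ between edges $i$ and $t$, rooted at $v_t$. We claim that its descent outputs $v_{i+1}$ with probability at least $m^{-4}$.

In this rooted tree, $s(v_j)=b_{i+1}+\dots+b_j\ge j-i$. If $j\le i+m$, then $s(v_j)\le B_i\le m^3$, so the descent makes no move from $v_j$.

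If $j=i+m+r$ with $r\ge1$, then $f(v_{j-1})\ge r$, because it counts $v_{i+m},\dots,v_{j-1}$. The values of $f$ at the other children of $v_j$ sum to at most $g_j$. Indeed, each vertex counted by them is joined to its parent by an edge of the $j$th bush that lies in $K_m(\tau)$. A move from $v_j$ therefore goes to $v_{j-1}$ with probability at least $(1+g_j^2/r^2)^{-1}$.

It follows that the descent stays on the path until it stops with probability at least $e^{-h_i}\ge1/m$. It then outputs $v_{i+1}$ with probability at least $m^{-3}$. This proves the claim. The symmetric claim holds on the other side of a good edge.

Now let edges $i<i'$ be good, with at least $m^{98}$ path edges strictly between them. The part $\sigma$ of $\tau$ between them has at most $m\ell=m^{101}$ vertices. A uniform oriented edge of $\sigma$ is one of the edges $(v_t,v_{t+1})$, $i<t<i'$, with probability at least $1/(2m^3)$. Given this, the two claims show that $(v_{i+1},v_{i'})$ is output with probability at least $m^{-8}$. So $(\sigma,v_{i+1},v_{i'})$ is a link.

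*Step 4: counting.* List the good edges in order, and form $2m+1$ consecutive groups of $m^{98}$ good edges each. This is possible for large $m$. Delete one edge from each odd-numbered group. There are $m^{98(m+1)}$ ways to do so.

Each choice cuts $\tau$ into $m$ links and two end pieces. Each end piece has one marked vertex, and the possible end pieces have total weight at most $\sum_{s\le n}sw_s\le n^2$. The ordered list of marked pieces, together with one of at most $\Delta^{m+1}$ gluings, determines $\tau$ and the deleted edges. Weights multiply under gluing. By (6), the weight in the lemma is at most
$$m^{-98(m+1)}\,n^4\,\Delta^{m+1}(Cm^{87})^m\le n^4e^{-m}$$
for large $m$. ∎

### 4.3 Proof of Theorem 3

**Lemma 9.** *Let $m\ge2$ and $M=m^{101}$. If a tree $\tau$ with $n$ vertices has no $m$-thin path, then*
$$|K_M(\tau)|\le\frac{100}{\log m}|K_m(\tau)|+\frac{3n}m .$$

*Proof.* Assume that $K_M$ is nonempty. An edge lying between two edges of $K_M$ also belongs to $K_M$, so $K_M$ forms a subtree. Each component of $\tau\setminus K_M$ contains exactly one vertex of this subtree. The component at a leaf of $K_M$ has at least $M$ vertices, so $K_M$ has at most $n/M$ leaves.

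Thus $K_M$ is a union of at most $2n/M$ edge-disjoint paths whose interior vertices have degree two in $K_M$. Cut these into paths of length $\ell=m^{100}$, discarding at most $2n\ell/M=2n/m$ edges.

The bushes of the resulting paths are distinct components of $\tau\setminus K_M$, so they are disjoint. The paths with $\sum b_j>m\ell$ therefore have total length at most $n/m$. Those with $\sum g_j>\ell\log m/100$ have total length at most $100|K_m|/\log m$. Since no path is thin, every path is of one of these two kinds. ∎

To prove Theorem 3, set
$$m_0=\lceil e^{\sqrt{\log n}}\rceil,\qquad m_{j+1}=m_j^{101}.$$
Let $J$ be the largest index with $m_J\le\sqrt n$. For large $n$ we have $c\log\log n\le J\le C\log\log n$.

By Lemmas 7 and 8, the probability that a uniform skeleton has an $m_j$-thin path for some $j<J$ is at most
$$Jn^4e^{-m_0}e^{C(\log n)^2}\le e^{-m_0/2}.$$
Outside this event, iterating Lemma 9 gives
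$$|K_{m_J}|\le\Big(\frac{100}{\sqrt{\log n}}\Big)^Jn+\frac{6n}{m_0}\le n\exp(-c(\log\log n)^2).$$
All but at most $2m_J$ edges of any path belong to $K_{m_J}$. The diameter of the polymer is therefore at most $|K_{m_J}|+2\sqrt n+1$. Decreasing $c$ completes the proof. ∎

### 4.4 Proof of Theorem 2(b)

We concatenate polymers of small span, in the spirit of [12]. With $c$ as in Theorem 3, let
$$n=\big\lfloor T\exp\big(\tfrac c2(\log\log T)^2\big)\big\rfloor .$$
For large $T$, Theorem 3 shows that at least $a_n/2$ polymers of size $n$ meet at most $T/2$ layers.

In each of these, mark one site minimizing $x$ and one maximizing $x$. At least $a_n/(2T)$ of them have the same difference between the $y$-coordinates of the two marks. Call this family $\mathcal G$. Let $\mathcal G'$ be its image, marks included, under $y\mapsto-y$.

Form a chain of pieces taken alternately from $\mathcal G$ and $\mathcal G'$, with the first left mark at the origin. Place each subsequent left mark at the preceding right mark plus $\mathbf e_1$. Add the bond between them, except in the case of site animals.

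Every piece has a mark in layer $0$, so the chain meets at most $T$ layers. The pieces have disjoint $x$-ranges and known sizes, so they can be recovered from left to right. Each piece adds at most $n+1$ to the size. Intermediate sizes are obtained by appending a straight segment in direction $\mathbf e_1$. By Lemma 7,
$$\lambda_T\le\log\mu-\frac{\log(a_n/(2T))}{n+1}\le\frac{C(\log n)^2}{n}\le\frac1T\exp\big(-\tfrac c4(\log\log T)^2\big)$$
for all large $T$. This proves Theorem 2(b) and completes the proof of Theorem 1. ∎
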